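# Linear-Size Roundtrip Spanners via Clans of Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** A roundtrip spanner of a weighted directed graph is a subgraph that approximately preserves, for every pair $u,v$, the length of the shortest trip from $u$ to $v$ and back. Undirected graphs have spanners with $O(n)$ edges and stretch $O(\log n)$. For directed graphs, the size bounds obtained since the work of Roditty, Thorup and Zwick are all $\Omega(n\log n)$. We close this gap: every weighted digraph has a roundtrip spanner with $O(n)$ edges and stretch $O(\log n)$, which is optimal. More generally, for every $k$ and $\epsilon>0$ we obtain stretch $2k-1$ with $O_\epsilon(n^{1+(1+\epsilon)/k})$ edges.

The construction resembles the clan embeddings of Filtser and Le. A well-connected set of vertices cannot be contracted in a digraph. We represent it instead by a small clan of shortest paths that cross it, and bound the number of these copies by a power of its size.

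## 1 Introduction

A $t$-spanner of a weighted undirected graph is a subgraph in which no distance grows by a factor larger than $t$. Althöfer et al. [ADDJS93] showed that every $n$-vertex graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges, which is tight under Erdős' girth conjecture. At $k=\log n$ the spanner has only $O(n)$ edges.

Directed graphs have no sparse spanners: a complete bipartite graph oriented from left to right needs all of its edges. Cowen and Wagner [CW00] proposed to preserve the *roundtrip distance* $d(u,v)=\vec d(u,v)+\vec d(v,u)$, where $\vec d$ is the directed distance. A subgraph $H$ is a *$t$-roundtrip spanner* if $d_H(u,v)\le t\cdot d(u,v)$ for all $u,v$.

Roditty, Thorup and Zwick [RTZ08] constructed sparse roundtrip spanners of stretch $2k+\epsilon$. Cen, Duan and Gu [CDG20] reached stretch $2k-1$ with $O(kn^{1+1/k}\log n)$ edges. Recently, Chechik and Lifshitz [CL26] singled out the remaining factor $k\log n$ and studied directed analogs of the Thorup–Zwick tree covers [TZ05]. However, even the undirected Thorup–Zwick bound, $O(kn^{1+1/k})$, is $\Omega(n\log n)$ for every $k$. To our knowledge, the following question was open, even for polylogarithmic stretch.

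> *Does every weighted digraph have a roundtrip spanner with $O(n)$ edges and stretch $O(\log n)$?*

We answer it affirmatively.

**Theorem 1 (Roundtrip spanners).** *For every $\epsilon\in(0,1]$ and integer $k\ge1$, every $n$-vertex digraph with positive weights has a $(2k-1)$-roundtrip spanner with $O_\epsilon(n^{1+(1+\epsilon)/k})$ edges. The hidden constant depends only on $\epsilon$. The spanner can be computed deterministically in polynomial time.*

**Corollary 1 (Linear size).** *Every such digraph has an $O(\log n)$-roundtrip spanner with $O(n)$ edges.*

Corollary 1 is optimal. For every constant $C$ there are graphs with $Cn$ edges and girth $\Omega_C(\log n)$. Replace each edge by two opposite directed edges. Unless the stretch is $\Omega_C(\log n)$, a roundtrip spanner must keep at least one of the two.

| Reference | Graphs | Stretch | Size | Size at $k=\log n$ |
|---|---|---|---|---|
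| [ADDJS93] | undirected | $2k-1$ | $O(n^{1+1/k})$ | $O(n)$ |
| [RTZ08] | directed | $2k+\epsilon$ | $O(\frac{k^2}{\epsilon}n^{1+1/k}\log(nW))$ | $O_\epsilon(n\log^2n\log(nW))$ |
| [CDG20] | directed | $2k-1$ | $O(kn^{1+1/k}\log n)$ | $O(n\log^2 n)$ |
| Theorem 1 | directed | $2k-1$ | $O_\epsilon(n^{1+(1+\epsilon)/k})$ | $O(n)$ |

*Table 1: Spanners and roundtrip spanners. Here $W$ is the ratio between the largest and smallest edge weights.*

Theorem 1 is new for $k=\Omega(\epsilon\log n/\log\log n)$. For smaller $k$ it follows from [CDG20]. We do not obtain the exact bound $O(n^{1+1/k})$ at stretch $2k-1$ when $k=o(\log n)$.

**Clans.** Filtser and Le [FL21] embed a metric into a tree by giving each point a *clan* of copies, one of which is its *chief*. Their region growing duplicates the boundary of a region rather than cutting it. A potential that is a power of the measure pays for the copies. Applied to the roundtrip metric, their theorem yields a structure of linear size, but its edges are not edges of the digraph. We also grow regions by measure, and we borrow their terminology, but the objects we duplicate are sets of vertices, and their copies are directed paths.

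### 1.1 Paper Overview

**Hubs.** Ball growing handles a single distance scale with $O(n)$ edges. The difficulty is to make different scales share edges. In an undirected graph one contracts the clusters of earlier scales. In a digraph, a short cycle may cross many clusters, each in a cheap direction. Replacing a crossing by a detour through the cluster's center costs the whole roundtrip diameter, and these costs add up.

We maintain disjoint sets called *hubs*. Each has at least polylogarithmically many vertices, and its diameter in the spanner is logarithmic in its size, relative to the current scale.

**Clans of paths.** Each hub $K$ receives a clan of copies. A copy is a shortest path that crosses $K$, so following it needs no detour. On average, the number of copies per scale is a small power of $|K|$. A route moves from one copy to another through a chief vertex, and only then pays the diameter of $K$. We choose the copies so that such a move uses up $\Omega(\log|K|)$ units of a total budget of $O(\log n)$.

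**Counting edges.** A copy may be long. However, $p$ shortest paths enter the vertices of $K$ through at most $2|K|+|K|^{2/3}p$ distinct edges. The linear term is paid once for all scales together, and the second term is small because clans are small.

**Light pairs.** If a pair has few vertices around it, there may be no hub nearby. In that case all relevant paths have few edges, and contraction does work.

### 1.2 Related Work

Fast constructions of roundtrip spanners appear in [PRSTV18, CLRS20, HJVX24]. Overlapping ball growing is due to Awerbuch and Peleg [AP90], and was used for roundtrip distances in [RTZ08, CDG20]. The latter works also use contraction to remove the dependence on $W$. One-to-many embeddings were studied by Bartal and Mendel [BM04] before [FL21].

Lemma 1 below is Bodwin's counting argument for directed distance preservers [Bod17]. Our choice of copies is a form of path buying [BKMP10]. Allowing larger clusters more connections is familiar from undirected linear-size spanners [Pet10].

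## 2 Preliminaries

Logarithms are in base 2 unless indicated. Among parallel edges only the lightest is kept. We write $B(u,\rho)=\{v:d(u,v)\le\rho\}$ and $\mathrm{diam}_H(K)=\max_{x,y\in K}d_H(x,y)$, where paths may leave $K$. We use one earlier result as a black box.

**Theorem 2 ([CDG20]).** *For every integer $k\ge1$, a $(2k-1)$-roundtrip spanner with $O(kn^{1+1/k}\log n)$ edges can be computed deterministically in polynomial time.*

**Tours and arcs.** Break ties lexicographically, so that the shortest path $P(u,v)$ is unique and its subpaths are also chosen shortest paths. For $u\ne v$ with $d(u,v)<\infty$, the *tour* $C(u,v)$ is the closed walk $P(u,v)$ followed by $P(v,u)$. An *arc* of the tour is a subpath of one of these two paths.

Any two vertices $x,y$ on a tour split it into a walk from $x$ to $y$ and a walk from $y$ to $x$. Together these consist of at most four arcs. In particular, $d(x,y)$ is at most the weight of the tour.

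**Lemma 1 ([Bod17]).** *For every vertex set $K$, any $p$ chosen shortest paths contain at most $2|K|+|K|^{2/3}p$ distinct edges with head in $K$. The same holds for edges with tail in $K$.*

*Proof.* Let $q_v$ count the distinct edges entering $v$. Say that three paths *meet* at $v$ if they enter $v$ through three distinct edges. Suppose three paths meet at two vertices. Two of the paths visit these vertices in the same order, so they coincide in between and enter the later vertex through the same edge. This is a contradiction.

Hence $\sum_{v\in K}\binom{q_v}{3}\le\binom p3$, and so $\sum_{v\in K}\max\{q_v-2,0\}^3\le p^3$. Hölder's inequality gives the bound. The case of tails is symmetric. ∎

**Carving.** Let $\mathcal S$ be a family of closed walks, each of weight at most $\rho$. Call two vertices adjacent if they lie on a common walk of $\mathcal S$. Let $B_j=B_{\mathcal S}(z,j)$ be the set of vertices within $j$ adjacency steps of $z$.

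To *carve* $B_j$, take the union of the walks that meet $B_j$, whose vertex set is $B_{j+1}$. Add to the spanner a shortest-path out-tree and in-tree of this union, rooted at $z$, and delete these walks from $\mathcal S$. This adds at most $2|B_{j+1}|$ edges. Every vertex of $B_{j+1}$ is then within roundtrip distance $(j+1)\rho$ of $z$, and no remaining walk meets $B_j$.

**Lemma 2.** *Let $\gamma>1$ and $\gamma^\ell\ge M$. Let $U$ be the set of vertices on the walks of $\mathcal S$, and suppose $|B_{\mathcal S}(z,\ell)|<M$ for all $z\in U$. Then there is a set of at most $2\gamma|U|$ edges with the following property. Any two vertices on a walk of $\mathcal S$ are joined in it by two opposite walks of total weight at most $2\ell\rho$, each with fewer than $2M$ edges.*

*Proof.* While a walk remains, pick a vertex $z$ on it and carve $B_j$ for the least $j$ with $|B_{j+1}|\le\gamma|B_j|$. We have $j<\ell$, as otherwise $|B_\ell|>\gamma^\ell\ge M$. The carved sets are disjoint, which gives the size bound. Two vertices on a deleted walk are joined through $z$, using trees with fewer than $M$ vertices. ∎

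## 3 Reduction to a Polynomial Range of Distances

Fix constants $\eta\in(0,\frac1{40}]$ and $c\ge1$. From now on $O(\cdot)$ may depend on them, and $n$ is sufficiently large in terms of them. Let
$$2\le g\le\log^c n,\qquad \kappa=\log_g n,\qquad t=(2+40\eta)\kappa\le 3\log n .$$
Our main task is the following version of Theorem 1 for a bounded range of distances.

**Lemma 3.** *Let $G$ be a digraph with $N\le n$ vertices, and let $R>0$. There is a subgraph $H$ with $O(g^{1+\eta}N)$ edges such that $d_H(u,v)\le t\cdot\max\{d(u,v),R\}$ whenever $d(u,v)\le nR$.*

We first deduce the theorem from it.

*Proof of Theorem 1.* For an integer $j$, join $u$ and $v$ whenever $d(u,v)\le n^{j-4}$, and let $\mathcal P_j$ be the partition into connected components. Contract the parts. Then delete every part whose roundtrip distance to all other parts exceeds $n^{j+1}$. Call the result $G_j$, and let $N_j$ be its number of vertices. Apply Lemma 3 to each nonempty $G_j$ with $R=n^j$, and let $H$ consist of the corresponding edges of $G$.

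*Size.* A part has roundtrip diameter at most $n^{j-3}$ in $G$. So two parts at roundtrip distance at most $n^{j+1}$ after contraction contain vertices at distance at most $n^{j+1}+2n\cdot n^{j-3}\le n^{j+2}$ in $G$. They therefore lie in one part of $\mathcal P_{j+6}$. Thus $N_j\le2(|\mathcal P_j|-|\mathcal P_{j+6}|)$ and $\sum_jN_j\le12n$. Hence $H$ has $O(g^{1+\eta}n)$ edges.

*Stretch.* We show $d_H(u,v)\le(t+1)d(u,v)$ by induction on $d(u,v)$. Let $n^j<d(u,v)\le n^{j+1}$. Then $u$ and $v$ are in different parts, and the image of their tour survives in $G_j$. Lemma 3 gives two opposite paths between these parts, of total weight at most $t\cdot d(u,v)$. Lifting them to $G$ requires at most $2n$ crossings of parts. By induction, each costs at most $n(t+1)n^{j-4}$ in $H$. The total extra cost is at most $n^j<d(u,v)$.

*Parameters.* If $n$ is bounded in terms of $\epsilon$, output $G$. If $n^{\epsilon/k}\ge\log^2n$, then $k\log n\le n^{\epsilon/k}$ and Theorem 2 suffices. Otherwise $k>\epsilon\log n/(2\log\log n)$, and we take
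$$\eta=\epsilon/100,\qquad c=4/\epsilon,\qquad g=\max\{2,\;n^{(1+\epsilon/2)/k}\}.$$
Then $g\le\log^cn$ and $\kappa\le k/(1+\epsilon/2)$. The stretch is at most $(2-0.4\epsilon)k+1\le2k-1$, and $g^{1+\eta}\le4n^{(1+\epsilon)/k}$. All the constructions below are deterministic and take polynomial time. ∎

It remains to prove Lemma 3. Fix $G$ and $R$, and set
$$M=(g\log n)^{12},\qquad\gamma=g^\eta,\qquad\ell=\lceil\log_\gamma M\rceil,\qquad\sigma=\log^{1/3}n,\qquad\lambda=300/\eta^2 .$$
Since $\ell=O(\log\log n)$ and $\kappa\ge\log n/(c\log\log n)$, we have
$$2\ell+1\le\sigma,\qquad 4\lambda\ell\sigma^2\le\kappa,\qquad \ell+5\le\eta\kappa/2. \tag{1}$$
For a pair $u\ne v$ with $d(u,v)\le nR$, write $\delta=\max\{d(u,v),R\}$. The pair $(u,v)$ is *light* if $|B(u,\sigma^2\delta)|<M$, and *heavy* otherwise.

**Lemma 4 (Heavy pairs).** *There is a subgraph with $O(g^{1+\eta}N)$ edges in which every heavy pair has roundtrip distance at most $t\delta$.*

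**Lemma 5 (Light pairs).** *There is a subgraph $H_0$ with $O(\gamma N)$ edges with the following property. Let $H\supseteq H_0$ and let $(u,v)$ be light. If the bound of Lemma 3 holds in $H$ for all pairs at smaller roundtrip distance, then $d_H(u,v)\le t\delta$.*

Lemma 3 follows by taking the union of the two subgraphs and using induction on $d(u,v)$.

## 4 Heavy Pairs (Lemma 4)

We perform $O(1)$ separate *runs*, one for each value $R_0=(1+\eta)^aR$ in $[R,\lambda R)$, where $a$ is an integer. A run processes the scales $R_i=\lambda^iR_0$ for $i=0,\dots,L=\lceil2\log n\rceil$. For every $\delta\in[R,nR]$, some run has a scale with $\delta\le R_i\le(1+\eta)\delta$. The subgraph of Lemma 4 is the union of the outputs of all runs.

### 4.1 The Construction

A run maintains a subgraph $H$ and a family of disjoint vertex sets called *hubs*. Both are initially empty. Every hub has at least $M$ vertices, and may gain vertices but never loses any. A vertex outside all hubs is *free*. An *item* is a hub or a free vertex.

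Each item has a *delay* $D$ and a *prize* $\pi$. For a free vertex both equal 1. For a hub,
$$D(K)=\Big\lceil\tfrac1{36}\log_g|K|\Big\rceil,\qquad \pi(K)=\log^2n\cdot|K|^{2/3}\cdot g^{D(K)} .$$
The *measure* of an item is $\mu(x)=\pi(x)(2g)^{D(x)}$. A free vertex has measure $2g$. A hub has measure at most $\log^2n\cdot|K|^{2/3}g^{3D(K)}\le\log^2n\cdot g^3|K|^{3/4}$. As $|K|\ge M$, at all times
$$\sum_{\text{hubs }K}\mu(K)\le N/\log n. \tag{2}$$
We will maintain the following invariant at the start of scale $i$:
$$\mathrm{diam}_H(K)\le\eta R_i\,D(K)\qquad\text{for every hub }K. \tag{3}$$

At the start of scale $i$, all tours of weight at most $R_i$ are *alive*. The scale has two steps. Changes to the hubs take effect only when the scale ends.

**Step 1: growing around hubs.** While some hub $K_0$ has not been absorbed in this scale, grow a *cluster* from it in discrete time $a=0,1,2,\dots$

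- At time 0, the item $K_0$ is *touched*.
- An item $x$ first touched by this cluster at time $s_x$ is *absorbed* at time $s_x+D(x)$.
- When $x$ is absorbed, every alive tour meeting $x$ is *activated*, and all items on these tours are touched.

Define
$$F(a)=\sum_{x\text{ touched by time }a}\pi(x)\,(2g)^{\min\{a-s_x,\;D(x)\}} .$$
An absorbed item contributes its measure to this sum. Stop at the first time $a^*$ at which the absorbed items contribute at least half of it, and write $F=F(a^*)$.

Connect the cluster as described in Section 4.2. The activated tours then die. If the absorbed free vertices contribute at least $F/4$, they join $K_0$.

Alive tours never meet an item absorbed by an earlier cluster of the scale. So each item is absorbed at most once per scale, although it may be touched by many clusters.

**Step 2: founding hubs.** Now alive tours contain only free, unabsorbed vertices. While some $z$ has $|B_\ell|\ge M$ with respect to the alive tours, carve $B_j$ for the least $j\ge\ell$ with $|B_{j+1}|\le g|B_j|$. The vertices of $B_{j+1}$ count as touched. The vertices of $B_j$ count as absorbed, and form a new hub. Since $|B_j|\ge g^{j-\ell}$,
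$$j\le\ell+\log_g|B_j|\le\ell+\kappa. \tag{4}$$

**Leftover tours.** Let $\mathcal L_i$ be the family of tours still alive after Step 2. Let $T_i$ be the set of free vertices touched during scale $i$, with $T_{L+1}=\emptyset$. After the last scale, for each $i$, let $\mathcal S_i$ consist of the tours of $\mathcal L_i$ whose vertices all lie in $T_i\cup T_{i+1}$. By the stopping rule of Step 2, Lemma 2 applies to $\mathcal S_i$ with $\rho=R_i$. We add the resulting edges to $H$.

### 4.2 The Clans of a Cluster

Fix a cluster of Step 1 at scale $i$, and assume (3). Let $\Theta=\lceil\log_gF\rceil$.

At every time $a<a^*$, unabsorbed items contribute more than half of $F(a)$. Their terms grow by a factor $2g$ in the next step, so $F(a+1)>gF(a)$. Every touched hub satisfies $g^{D(K)}\le\pi(K)\le F$. Finally, $F\le3gn$ by (2). Hence
$$a^*\le\Theta,\qquad D(K)\le\Theta\ \text{ for touched hubs }K,\qquad\Theta\le\kappa+4. \tag{5}$$

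Define an auxiliary digraph $A$ on the vertices of the touched items. It has two kinds of edges.

- Each arc of an activated tour gives an edge from its first vertex to its last. The length is the weight of the arc plus a surcharge $\eta R_i$.
- Any two vertices $x,y$ of the same touched hub give a *hub move* from $x$ to $y$, of length $\vec d_H(x,y)$.

Fix a root $r\in K_0$. Let $\Phi(x)$ be the distance in $A$ from $r$ to $x$, and $\Phi'(x)$ the distance from $x$ to $r$.

**Claim 1.** *Every vertex $x$ on an activated tour satisfies $\Phi(x)+\Phi'(x)\le(1+5\eta)R_i(\Theta+1)$.*

*Proof.* We show by induction on $a$ that the vertices of an item absorbed at time $a$ satisfy $\Phi+\Phi'\le(1+5\eta)R_ia$. For $K_0$ this follows from (3).

A tour activated at time $a$ contains a vertex of such an item. Going around the tour from there uses at most four arcs. So every vertex on the tour satisfies
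$$\Phi+\Phi'\le(1+5\eta)R_ia+(1+4\eta)R_i.$$
An item with delay $D$ that is first touched by this tour has diameter at most $\eta R_iD$ and is absorbed at time $a+D$. As $1+4\eta+\eta D\le(1+5\eta)D$, the induction goes through. The claim follows from the displayed bound and $a^*\le\Theta$. ∎

Given a set $\mathcal A$ of arcs, the *clan* $f(K)$ of a hub $K$ is the set of arcs in $\mathcal A$ that contain an edge with head in $K$. The next lemma bounds the weighted number of copies, and plays the role of the distributional clan embedding of [FL21]. It is proved in Section 4.4.

**Lemma 6 (Clans of paths).** *One can compute a set $\mathcal A$ of arcs and a set $E'$ of edges such that:*

1. *At most $F$ edges of $E'$ have a free head. Every other edge of $E'$ lies on an arc of $\mathcal A$.*
2. *$\sum_K|K|^{2/3}\,|f(K)|=O(F)$.*
3. *Every vertex $x$ on an activated tour satisfies $\vec d_{H\cup E'}(r,x)\le\Phi(x)+6\eta R_i\Theta$.*

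To *connect the cluster*, apply Lemma 6 once as stated and once with all directions reversed. Add both edge sets to $H$. By Claim 1, every vertex $x$ on an activated tour then satisfies
$$d_H(r,x)\le(1+17\eta)R_i(\Theta+1). \tag{6}$$

### 4.3 Proof of Lemma 4

**The invariant.** Every hub satisfies $12\le\log_g|K|\le36D(K)$. It suffices to show that a hub that changed during scale $i$ has diameter at most $\eta\lambda R_iD(K)=\frac{300}{\eta}R_iD(K)$.

Suppose that free vertices join $K_0$ in Step 1, producing $K$. Then $F\le8g|K|$, so $\Theta+1\le\log_g|K|+6\le\frac32\log_g|K|$. The new vertices lie on activated tours. By (6) and (3), all of $K$ is within $3R_i\log_g|K|$ of $r$. Its diameter is thus at most $216R_iD(K)$.

Suppose that $K=B_j$ is founded in Step 2. By (4) and $\ell\le\frac1\eta\log_g|K|+1$, we have $j+1\le\frac2\eta\log_g|K|$. The diameter is at most $2(j+1)R_i\le\frac{144}{\eta}R_iD(K)$. So (3) is maintained.

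**Size.** Consider a cluster of Step 1. If free vertices join its root, then $F$ is at most $8g$ times their number. Otherwise $F$ is at most four times the measure of the hubs it absorbs. A vertex joins a hub only once, and a hub is absorbed once per scale. By (2), summing over all clusters of the run,
$$\sum F\le8gN+4(L+1)N/\log n=O(gN). \tag{7}$$
This bounds the number of edges with a free head supplied by Lemma 6.

For the remaining edges, split the life of each hub into epochs according to $\lfloor\log|K|\rfloor$. Let $K_e$ be the hub at its largest during epoch $e$. Let $p_e$ be the sum of its clan sizes over the clusters of that epoch. By Lemma 1, at most $2|K_e|+|K_e|^{2/3}p_e$ distinct edges entering the hub are added during the epoch.

The sizes $|K_e|$ sum to at most four times the final size of the hub, and hubs are disjoint. Throughout epoch $e$ the hub has at least $|K_e|/2$ vertices. So by part 2 of Lemma 6 and (7), the total is $O(N)+O(\sum F)=O(gN)$. The reversed applications are symmetric.

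Step 2 adds at most $2g|B_j|$ edges when founding the hub $B_j$, and so $O(gN)$ edges in all. Together with (7), this also shows $\sum_i|T_i|=O(gN)$. The leftover tours therefore cost $O(\gamma gN)=O(g^{1+\eta}N)$ edges.

**Stretch.** Let $(u,v)$ be heavy and let $C=C(u,v)$. Choose a run and a scale with $\delta\le R_i\le(1+\eta)\delta$. If $C$ dies during scale $i$, then (4), (5), (6) and (1) give
$$d_H(u,v)\le2(1+17\eta)(\kappa+\ell+5)R_i\le2(1+17\eta)(1+\tfrac\eta2)(1+\eta)\kappa\delta\le t\delta .$$

Suppose instead that $C\in\mathcal L_i$. Call a vertex *untouched* at scale $h$ if it is free and not in $T_h$. If $x$ is untouched at scale $h$, no tour through $x$ dies in that scale. The stopping rule of Step 2 then implies $|B(x,R_h)|<M$.

As $(u,v)$ is heavy, every $x\in C$ has $|B(x,2\sigma^2\delta)|\ge M$. So $C$ has no untouched vertex at any scale with $R_h\ge2\sigma^2\delta$. Such a scale exists because $R_L\ge n^2R$. Let $h\ge i$ be the first scale at which $C$ has no untouched vertex. Then $R_h\le2\lambda\sigma^2\delta$, and there are two cases.

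- If $h=i$, the vertices of $C$ are free, because $C\in\mathcal L_i$. They all lie in $T_i$, so $C\in\mathcal S_i$.
- If $h>i$, then $C$ has an untouched vertex at scale $h-1$, so $C\in\mathcal L_{h-1}$. Its vertices are free and unabsorbed at that scale, and hence are free at scale $h$. They all lie in $T_h$, so $C\in\mathcal S_{h-1}$.

In both cases, Lemma 2 and (1) give $d_H(u,v)\le2\ell R_h\le4\lambda\ell\sigma^2\delta\le t\delta$. ∎

### 4.4 Choosing the Copies: Proof of Lemma 6

Regard a path in $A$ as a sequence of *positions*: all the vertices of its arcs, and the endpoints of its hub moves. We use the following property of a shortest path in $A$ starting at $r$:

$(\ast)$ *The portion between a position $x$ and a later position $y$ has length at most $\Phi(y)-\Phi(x)+\eta R_i$, not counting surcharges.*

Indeed, a prefix of an arc is an arc, so the length of the path up to $x$ is at least $\Phi(x)$. Its length up to $y$ is at most $\Phi(y)+\eta R_i$. Otherwise we could reach $y$ optimally and pay one more surcharge to resume the current arc, obtaining a shorter path.

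For each touched hub $K\ne K_0$, fix a vertex of $K$ on an activated tour, and let $W_K$ be a shortest path in $A$ from $r$ to it. By Claim 1 and the surcharges, $W_K$ has $O(\log n)$ arcs.

**The procedure.** We work in phases $\theta=\Theta,\Theta-1,\dots,0$. Each touched hub $K\ne K_0$ will receive a *stamp* $\theta(K)$ and a *chief* $\chi(K)\in K$. The chief of $K_0$ is $r$.

In phase $\theta$, the *anchors* are $K_0$ and the stamped hubs with $\theta(K)\ge\theta+D(K)$. The set of anchors is fixed within a phase, and can only grow from one phase to the next. The *suffix* of $K$ is the part of $W_K$ that starts at its last position in an anchor. Phase $\theta$ repeats the following operation for as long as possible.

> Find an unstamped hub $K\neq K_0$ whose suffix visits unstamped hubs, other than $K_0$, of total prize greater than $g^\theta$. *Buy* the suffix, adding its arcs to $\mathcal A$. Give each of these hubs the stamp $\theta$, and choose as its chief a vertex at which the suffix visits it.

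The suffix of $K$ visits $K$, and $\pi(K)>1$. So after phase 0 every touched hub other than $K_0$ is stamped.

Let $H^+$ consist of $H$, the edges of the arcs in $\mathcal A$, and all edges of activated tours that have a free head. Take a shortest-path out-tree of $H^+$ from $r$, and let $E'$ be its edges outside $H$. Each touched free vertex contributes at least 1 to $F$ and has at most one incoming tree edge. This proves part 1.

**The number of copies.** Suppose the suffix of $K$ is bought in phase $\theta$. For $1\le j\le\Theta$, let $\mathcal K_j$ be the set of hubs with delay $j$ that the suffix visits after its first position. We claim that
$$\sum_{K'\in\mathcal K_j}\pi(K')\le g^{\theta+j}.$$
If $\theta+j>\Theta$, this holds because the total prize is at most $F$. Otherwise, consider the end of phase $\theta+j$. The hubs of $\mathcal K_j$ are not anchors in phase $\theta$, so they were unstamped at that time. The hub $K$ was unstamped too, and its suffix contained the present one. Since that phase ended, the claim holds.

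By the definition of $\pi$, it follows that $\sum_{K'\in\mathcal K_j}|K'|^{2/3}\le g^\theta/\log^2n$. There are $O(\log n)$ values of $j$, and the suffix has $O(\log n)$ arcs. The purchase therefore increases $\sum_{K'}|K'|^{2/3}|f(K')|$ by $O(g^\theta)$. It also stamps hubs of total prize greater than $g^\theta$. Each hub is stamped once and the total prize is at most $F$, which proves part 2.

**Distances.** Let $e(K)=\vec d_{H^+}(r,\chi(K))-\Phi(\chi(K))$, so that $e(K_0)=0$. Suppose $K$ was stamped by a suffix starting at a vertex $x$ of the anchor $K'$. We reach $\chi(K)$ by going to $\chi(K')$, moving to $x$ in $H$, and following the suffix. Using $(\ast)$, the inequality $\Phi(\chi(K'))\le\Phi(x)+\vec d_H(x,\chi(K'))$, and (3), we get
$$e(K)\le e(K')+d_H(\chi(K'),x)+\eta R_i\le e(K')+2\eta R_iD(K').$$

Follow these links back to $K_0$. Whenever $K'\ne K_0$, we have $\theta(K')\ge\theta(K)+D(K')$. So the delays of these intermediate hubs sum to at most $\Theta$. Also $D(K_0)\le\Theta$ by (5). Hence $e(K)\le4\eta R_i\Theta$.

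One more move inside the hub shows that every vertex $y$ of a touched hub $K$ satisfies
$$\vec d_{H^+}(r,y)\le\Phi(y)+e(K)+d_H(\chi(K),y)\le\Phi(y)+5\eta R_i\Theta .$$
Finally, let $x$ be a free vertex on an activated tour. Take a shortest path in $A$ from $r$ to $x$, and let $y$ be its last position in a hub. All edges after $y$ have free heads, so they belong to $H^+$. By $(\ast)$, $\vec d_{H^+}(r,x)\le\Phi(x)+6\eta R_i\Theta$. Distances from $r$ are the same in $H\cup E'$ as in $H^+$, which proves part 3. ∎

## 5 Light Pairs (Lemma 5)

Let $\Lambda=48M\log n$ and $\rho_j=\sigma^jR$ for $j\ge0$. Define nested nets $Y_j$ as follows. If $\rho_j/\Lambda<R$, let $Y_j=V$. Otherwise, let $Y_j$ be a maximal subset of $Y_{j-1}$ with pairwise roundtrip distances at least $\rho_j/\Lambda$. Every vertex is within $2\rho_j/\Lambda$ of $Y_j$. Assigning each vertex to a nearest net point partitions $V$ into *cells* of diameter at most $4\rho_j/\Lambda\le\rho_j$.

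For each $j$ up to the first with $\rho_j\ge nR$, contract the cells. Consider the tours $C(u,v)$ that have weight at most $\rho_j$, meet at least two cells, and satisfy $|B(u,\sigma\rho_j)|<M$. Let $\mathcal C_j$ be the family of their images, and let $U_j$ be the set of cells they meet.

Take a cell on the image of such a tour $C(u,v)$. Every cell within $\ell$ adjacency steps of it contains a vertex within distance $(2\ell+1)\rho_j\le\sigma\rho_j$ of $u$. So there are fewer than $M$ such cells, and Lemma 2 applies to $\mathcal C_j$. Let $H_0$ consist of the resulting edges of $G$, over all $j$.

**Size.** Let $q$ be the least integer with $\sigma^q>4\Lambda$. As $\Lambda$ is polylogarithmic in $n$, we have $q=O(1)$. The net point of a cell in $U_j$ has another point of $Y_j$ within distance $\rho_j+4\rho_j/\Lambda\le2\rho_j$. The points of $Y_{j+q}$ are more than $4\rho_j$ apart. So those net points of $U_j$ that survive in $Y_{j+q}$ have distinct neighbors in $Y_j\setminus Y_{j+q}$.

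Thus $|U_j|\le2|Y_j\setminus Y_{j+q}|$ and $\sum_j|U_j|\le2qN$. By Lemma 2, $H_0$ has $O(\gamma N)$ edges.

**Stretch.** Let $(u,v)$ be light, and let $j$ be least with $\rho_j\ge\delta$. Then $\rho_j\le\sigma\delta$, so $|B(u,\sigma\rho_j)|<M$.

If $\rho_j/\Lambda<R$, the cells are singletons. Otherwise $j\ge1$ and $d(u,v)>\rho_j/\sigma>4\rho_j/\Lambda$. In that case two vertices in one cell are closer than $u$ and $v$, so by hypothesis their roundtrip distance in $H$ is at most $4t\rho_j/\Lambda$.

In either case $u$ and $v$ lie in different cells, and the image of their tour belongs to $\mathcal C_j$. Lemma 2 gives two opposite walks between their cells, of total weight at most $2\ell\rho_j$. Lifting these walks requires at most $4M$ crossings of cells, at a total cost of at most $16Mt\rho_j/\Lambda\le\rho_j$. By (1),
$$d_H(u,v)\le(2\ell+1)\rho_j\le\sigma^2\delta\le t\delta .$$
This proves Lemma 5, and completes the proof of Theorem 1. ∎
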